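\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\rf}{\mathrm{f}}
\newcommand{\rc}{\rho_{\mathrm{c}}}
\newcommand{\oo}{\infty}
\newcommand{\pd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Pm}{P^{\mathrm{mix}}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Supercritical sharpness of the quantum Ising model]
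{The phase transition of the quantum Ising model is sharp from both sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum Ising model with transverse field on $\ZZ^d$, $d\ge2$, is shown
to have exponentially decaying truncated correlations throughout its ordered
phase, in the ground state and at every positive temperature. It follows
that the Hamiltonian with plus boundary condition has a spectral gap,
uniformly in the volume, if and only if the coupling is not critical. It is
shown also that the free and plus states have the same even correlations,
and that the magnetization is continuous in the ordered phase. The proof
combines the random-parity representation with a large-deviation estimate on
`thin' sets, obtained by integrating an inequality of Lebowitz. No theorem
on percolation in slabs is required.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

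Bj\"ornberg and Grimmett \cite{BG}, and independently Crawford and Ioffe
\cite{CI}, used graphical methods to prove that the phase transition of the
quantum Ising model is sharp: the two-point function decays exponentially
below the critical point, and stays bounded away from zero above it. Their
results give no rate of convergence in the ordered phase, and so leave open
whether that phase has a spectral gap. We settle these questions here.

Let $V\subset\ZZ^d$ be finite. The Hamiltonian with plus boundary condition
acts on $\bigotimes_{v\in V}\CC^2$ by
\begin{equation}\label{ham}
H_V^+=-\tfrac12\lambda\sum_{uv:\,u,v\in V}\s^{(3)}_u\s^{(3)}_v
-\tfrac12\lambda\sum_{uv:\,u\in V,\,v\notin V}\s^{(3)}_u
-\delta\sum_{v\in V}\s^{(1)}_v,
\end{equation}
where $uv$ runs over edges of $\ZZ^d$, and $\s^{(1)}$, $\s^{(3)}$ are Pauli
matrices. We take $\delta=1$, which is no loss of generality, and write
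$\rho=\lambda>0$. Let $\gap(H_V^+)$ be the difference between the two lowest
eigenvalues, counted with multiplicity.

At inverse temperature $\beta\in(0,\oo]$, the model is represented by a
space--time Ising model on $\ZZ^d\times\Sb$. Here $\Sb$ is a circle of
circumference $\beta$, or the real line in the ground state $\beta=\oo$. We
write $\el\cdot\er^+$ and $\el\cdot\er^\rf$ for the infinite-volume states
with plus and free boundary conditions; see Section \ref{sec-models}. The
magnetization and critical point are
$$
M(\rho)=\el\s_0\er^+,\qquad \rc^\beta=\inf\{\rho:M(\rho)>0\},
$$
and $0<\rc^\beta<\oo$ when $d\ge2$. Theorem 1.1 of \cite{BG} states that
$\el\s_x\s_y\er^+$ decays exponentially if $\rho<\rc^\beta$, and is at least
$M(\rho)^2$ if $\rho>\rc^\beta$. Our main result is the following, in which
$\|\cdot\|$ is the supremum norm.

\begin{theorem}\label{main}
Let $d\ge2$, $\beta\in(0,\oo]$ and $\rho\ne\rc^\beta$. There exist
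$C,\alpha\in(0,\oo)$ such that
$$
0\le\el\s_x\s_y\er^+-M(\rho)^2\le Ce^{-\alpha\|x-y\|},
\qquad x,y\in\ZZ^d\times\Sb.
$$
\end{theorem}

For the Hamiltonian itself we obtain a characterization of the critical
point.

\begin{theorem}\label{gapthm}
Let $d\ge2$. Then $\inf_V\gap(H_V^+)>0$ if and only if $\rho\ne\rc^\oo$. The
infimum is over all finite non-empty $V\subset\ZZ^d$.
\end{theorem}

The next theorem is needed in the proof. Part (i) is the spin form of the
equality of the free and wired measures, which is anticipated in
\cite[Remark 6.1]{BG}.

\begin{theorem}\label{uniq}
Let $d\ge2$ and $\beta\in(0,\oo]$.

(i) For all $\rho>0$, and all finite $A\subset\ZZ^d\times\Sb$ of even
cardinality, $\el\s_A\er^\rf=\el\s_A\er^+$, where $\s_A=\prod_{x\in A}\s_x$.

(ii) The function $M$ is continuous on $(\rc^\beta,\oo)$.
\end{theorem}

The case $d=1$ is exactly solvable \cite{Pf}, and we do not consider it. For
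$d\ge2$, Crawford and Ioffe \cite{CI} proved exponential decay of truncated
correlations in a non-zero longitudinal field. In zero field and with
$\rho>\rc^\beta$, we know of earlier results only in the perturbative regime
of large $\rho$; see \cite{BKU} for example. Bj\"ornberg \cite{Bj} proved
that $M(\rc^\beta)=0$, except possibly when $d=2$ and $\beta<\oo$.

For the classical Ising model, the analogue of Theorem \ref{uniq} is due to
Bodineau \cite{Bod2} and Raoufi \cite{Ra}. The analogue of Theorem
\ref{main} is due to Duminil-Copin, Goswami and Raoufi \cite{DGR}. A simpler
proof, with stronger conclusions on random currents, was found recently by
Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS}; see also \cite{GLMX}
for finite-range and semi-infinite models. The proofs in \cite{DGR,GPPS}
rest on Bodineau's theorem on percolation in slabs \cite{Bod1,Sev}, of which
we know no quantum version. These results do not pass to the quantum model
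by discretizing time, since they give no control of their constants as the
mesh tends to zero. In addition, the even edges which give the classical
double current its independent `sprinkling' in the spatial directions
disappear in this limit.

Our argument runs as follows. A truncated correlation is bounded by the
probability that a long odd path of the random-parity representation is not
connected to the boundary. From such a path we extract a `thin' family of
blocks, chosen from only exponentially many candidates. If the boundary
cluster reaches many of these blocks, it has many chances to join the path.
If it misses many of them, the product of two independent spin
configurations has no preferred sign there. We show that the latter is very
unlikely by estimating a Laplace transform.

Several ingredients are borrowed. The use of an odd path to force many
attempts at a connection comes from \cite{DGR,GPPS}. The integration of
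Lebowitz's inequality \cite{Leb} in the coupling constant is the method by
which Lebowitz and Pfister \cite{LP} bounded the surface tension; it is also
the starting point of \cite{Bod1,Sev}. The extraction of a sparse subset of
a path is in the spirit of the tree embeddings used for random
interlacements, as in \cite{Rath}. Further debts are recorded where they
arise.

The models are defined in Section \ref{sec-models}, and three lemmas on the
random-parity representation are proved in Section \ref{sec-parity}. Theorem
\ref{uniq}(i) is proved in Section \ref{sec-free}. Section \ref{sec-ld}
contains the large-deviation estimate, and the proof of Theorem
\ref{uniq}(ii). Theorem \ref{main} is proved in Section \ref{sec-proof}, and
its consequences, including Theorem \ref{gapthm}, in Section \ref{sec-cons}.

\begin{remark}\label{open}
The conclusion of Theorem \ref{main} fails at $\rho=\rc^\beta$ whenever
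$M(\rc^\beta)=0$; see Theorem \ref{known}. Thus the question of exponential
decay is now decided for all $(d,\beta,\rho)$ with $d\ge2$, except at the
critical point when $d=2$ and $\beta<\oo$. We do not resolve that case. Nor
do we obtain an explicit lower bound for $\alpha$, or a gap above the two
lowest levels under periodic boundary conditions.
\end{remark}

\section{Classical and quantum Ising models}\label{sec-models}

We fix $d\ge2$ and $\beta\in(0,\oo]$, and abbreviate $\rc^\beta$ to $\rc$.

\subsection{Space--time Ising model}
A \emph{region} is a set $\La=V\times I$ with $V\subset\ZZ^d$ finite, where
$I=\Sb$ if $\beta<\oo$, and $I$ is a bounded interval if $\beta=\oo$. Under
the \emph{a priori} measure, the functions $t\mapsto\s_{(v,t)}$, $v\in V$,
are independent Markov chains on $\{-1,+1\}$ which flip at rate $1$. They
are conditioned to be periodic if $\beta<\oo$. For a step function
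$\g:\La\to\RR$, let $\s(\g)=\int_\La\g(x)\s_x\,dx$. The space--time Ising
measure with field $\g$ has density proportional to
\begin{equation}\label{dens}
\exp\Bigl\{\tfrac12\rho\sum_{uv}\int_I\s_{(u,t)}\s_{(v,t)}\,dt+\s(\g)\Bigr\}.
\end{equation}
For the \emph{free} boundary condition, the sum is over edges with both
endpoints in $V$. For the \emph{plus} boundary condition, we set $\s=+1$ off
$\La$ and sum over edges with at least one endpoint in $V$; if $\beta=\oo$,
the chains are also required to equal $+1$ at both ends of $I$. The
expectations are written $\el\cdot\er^\rf_{\La,\rho,\g}$ and
$\el\cdot\er^+_{\La,\rho,\g}$. We omit $\g$ when it is zero, and $\rho$ when
it is clear. The factor $\frac12$ in \eqref{dens} is chosen to match
\eqref{ham}. Let $\el F;F'\er=\el FF'\er-\el F\er\el F'\er$.

The {\sc gks}, {\sc fkg} and {\sc ghs} inequalities hold for these measures;
see \cite{BG,BjT}. By {\sc gks}, for $\g\ge0$ the correlations $\el\s_A\er$
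increase with $\rho$ and $\g$. They increase with $\La$ under the free
boundary condition, and decrease with $\La$ under the plus boundary
condition. This defines the translation-invariant limits
$\el\s_A\er^\rf\le\el\s_A\er^+$. The quantity $\el\s_0\er^+$ equals the
limiting magnetization as a positive field tends to zero, which is the order
parameter of \cite{BG}; see \cite[Sect.\ 2.1]{Bj}. The plus boundary
condition is a limit of positive fields, whence, by {\sc gks} and {\sc ghs},
\begin{equation}\label{ghs}
0\le\el\s_x;\s_y\er^+_\La\le\el\s_x;\s_y\er^+=\el\s_x\s_y\er^+-M(\rho)^2 .
\end{equation}

We shall use the following known results.

\begin{theorem}\label{known}
(a) \cite[Thms 1.1, 6.3, 6.6]{BG} If $\rho<\rc$, then $\el\s_x\s_y\er^+$
decays exponentially in $\|x-y\|$. If $\rho=\rc$, then
$\int\el\s_0\s_x\er^\rf\,dx=\oo$.

(b) \cite[Thm 1.1]{Bj} If $\beta=\oo$ or $d\ge3$, then $M(\rc)=0$.
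\end{theorem}

\subsection{Boxes and discretization}
Let $(D,T)=(d,\beta)$ if $\beta<\oo$, and $(D,T)=(d+1,1)$ if $\beta=\oo$. We
partition $\ZZ^d\times\Sb$ into \emph{cells} of length $T$, indexed by
$\ZZ^D$. These are the sets $v\times\Sb$ if $\beta<\oo$, and
$v\times[j,j+1)$ if $\beta=\oo$. A \emph{box} is the union of the cells
indexed by a rectangle of $\ZZ^D$. We write $B_r(z)$ for the box indexed by
$z+[-r,r]^D$.

Let $a=T/q$ be small, where $q$ is an integer. The lattice of \emph{mesh}
$a$ has vertex set $\ZZ^d\times(a\ZZ\cap\Sb)$, and two types of edge. A
\emph{spatial} edge $e$ joins $(u,t)$ to $(v,t)$, where $uv$ is an edge of
$\ZZ^d$, and has coupling $J_e=\frac12\rho a$. A \emph{temporal} edge joins
$(v,t)$ to $(v,t+a)$, and has coupling given by $e^{-2J_e}=a$. For a box
$B$, let $E(B)$ be the set of edges with both endpoints in $B$, and $\pd B$
the set of vertices of $B$ having a neighbour outside $B$.

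For a box $\La$, consider the classical Ising model on $(\La,E(\La))$ with
these couplings and with fields $a\g(x)$. To impose the plus boundary
condition, we join each edge leaving $\La$ to a \emph{ghost-vertex} $\G$
with spin $+1$. As $a\to0$, these models converge to the space--time models
on $\La$, by the Lie--Trotter formula; see \cite{Io}. In particular there is
convergence of the correlation functions, with time-coordinates rounded
down, and of exponential moments of $\s(\g)$ and of integrals of the product
of two independent copies. All percolation arguments will be carried out at
positive mesh, with constants that do not depend on $a$.

\begin{lemma}[Lebowitz \cite{Leb}]\label{leb}
Let $\el\cdot\er$ and $\el\cdot\er'$ be Ising models on the same finite
graph, whose couplings and fields satisfy $|J'|\le J$ and $|h'|\le h$. For
sets $A$, $A'$ of vertices,
$$
\el\s_A\s_{A'}\er-\el\s_A\s_{A'}\er'\ge
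\bigl|\el\s_A\er\el\s_{A'}\er'-\el\s_A\er'\el\s_{A'}\er\bigr|.
$$
\end{lemma}

\begin{proof}
Take independent samples $\s$, $\s'$, and let $\tau=\s\s'$. Given $\tau$,
the law of $\s$ is ferromagnetic with non-negative fields. Therefore
$\s_A\s_{A'}(1\pm\tau_A)(1\mp\tau_{A'})$ has non-negative mean, and the claim
follows on expanding the product.
\end{proof}

The inequality holds for the space--time model on letting $a\to0$.

\section{The random-parity representation}\label{sec-parity}

Throughout this section, $\La$ is a box with mesh $a$ and zero field. Let
$W$ be its vertex set, and $G$ the graph on $W\cup\{\G\}$ that encodes the
plus boundary condition. Write $\theta_e=\tanh J_e$, and $\s_e=\s_u\s_v$ for
$e=uv$.

A \emph{parity configuration} with sources $A\subseteq W$ is a set $\eta$ of
edges such that $A$ is the set of vertices of $W$ with odd degree in $\eta$.
We sample such configurations with probability proportional to
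$\prod_{e\in\eta}\theta_e$. Let $P^A$ govern three independent subsets of
the edges of $G$: a parity configuration $\eta_1$ with sources $A$, a parity
configuration $\eta_2$ with no sources, and a set $\xi$ which contains each
$e$ independently with probability $\theta_e^2$. The edges of
$$
\omega=\eta_1\cup\eta_2\cup\xi
$$
are called \emph{open}, and $\lra$ denotes connection by open edges. This is
the discrete form of the representation of \cite{BG}: the $\eta_i$
correspond to the odd parts of two colourings, and the temporal edges absent
from $\xi$ to the cuts.

The measure $\Pm$ is defined in the same way with $A=\varnothing$, except
that $\eta_2$ and $\xi$ are sampled on $G-\G$, and the edges of $\eta_1$
incident to $\G$ are not counted as open.

\subsection{The product of two copies}
For two spin configurations $\s$, $\s'$, let
$\psi_e=\exp\{J_e(\s_e+\s'_e)\}-1$. Then
\begin{equation}\label{psi}
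1=(1-\theta_e^2)\cosh^2J_e,\qquad
\psi_e=(\theta_e^2+\theta_e\s_e+\theta_e\s'_e+\theta_e^2\s_e\s'_e)\cosh^2J_e .
\end{equation}
Note that $\psi_e=0$ unless $\s\s'$ takes the same value at both ends of $e$.

Given $\omega$, define $\tau\in\{-1,+1\}^W$ by giving the sign $+1$ to the
cluster of $\G$, and independent uniform signs to the other clusters. The
next identity is a known form of the switching lemma; see \cite{AHL} and the
references therein for couplings of this type.

\begin{lemma}\label{xor}
Let $\s$, $\s'$ be independent samples from $\el\cdot\er=\el\cdot\er^+_\La$.
For any function $F$,
$$
\el\s_AF(\s\s')\er=\el\s_A\er\,E^A\bigl(F(\tau)\bigr).
$$
In particular, for distinct $x,y\in W$, $N\subseteq W$ and $h\ge0$,
\begin{gather}
\el\s_x;\s_y\er=\el\s_x\s_y\er P^{xy}(y\nlra\G),\label{trunc}\\
\el\s_x\s_y\er P^{xy}(N\nlra\G)\le
\Bigl\el\exp\Bigl\{-ha\sum_{w\in N}\s_w\s'_w\Bigr\}\Bigr\er.\label{disc}
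\end{gather}
\end{lemma}

\begin{proof}
The Boltzmann weight of $(\s,\s')$ is
$\prod_e(1+\psi_e)=\sum_\omega\prod_{e\in\omega}\psi_e$. By \eqref{psi}, with
$Z$ the partition function,
$$
\sum_{\s,\s'}\s_A\prod_{e\in\omega}\psi_e=Z^2\el\s_A\er P^A(\omega).
$$
A non-zero summand has $\s\s'$ constant on each cluster of $\omega$, and
equal to $+1$ on that of $\G$. The summand is unchanged by reversing $\s'$
on any other cluster. Hence each such value of $\s\s'$ contributes equally
to the sum, and the identity follows.

For \eqref{trunc}, take $F(\tau)=1-\tau_y$. For \eqref{disc}, take
$F(\tau)=\exp\{-ha\sum_N\tau_w\}$. On the event $\{N\nlra\G\}$ the exponent
has conditional mean zero given $\omega$, so that $F(\tau)$ has conditional
mean at least $1$.
\end{proof}

\subsection{Filling a box}
Call a box $B\subseteq\La$ \emph{full} if the open edges of $E(B)$ connect
all its vertices. The following is a version of the insertion tolerance of
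\cite[Sect.\ 2.2]{Bj}.

\begin{lemma}\label{fill}
There exists $p>0$, depending only on $\rho$, $\beta$ and the dimensions of
$B$, such that the following holds under both $P^A$ and $\Pm$, for all small
$a$. Conditional on $\eta_1$, and on $\eta_2$ and $\xi$ off $E(B)$, the box
$B$ is full with probability at least $p$.
\end{lemma}

\begin{proof}
Let $B=Q\times I$ and $\ell=|I|$. A temporal edge has
$\theta_e=(1-a)/(1+a)\ge e^{-3a}$. Thus $\xi$ contains every temporal edge
of $E(B)$ with probability at least $e^{-6|Q|\ell}$. It suffices to show
that, with conditional probability bounded below, $\eta_2$ contains an edge
of $uv\times I$ for every edge $uv$ of $Q$.

Fix $uv$, and condition on the states in $\eta_2$ of all edges other than
those of $uv\times I$ and the temporal edges of $E(B)$. Suppose $\eta_2$ has
no edge in $uv\times I$. For grid times $s<t$ in $I$, add to $\eta_2$,
modulo $2$, the boundary of the rectangle $uv\times[s,t]$. This preserves
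the sources and the conditioning. The weight is multiplied by at least
$e^{-6\ell}\tanh^2(\frac12\rho a)$, and $\eta_2$, $s$, $t$ can be recovered
from the result. There are at least $\ell^2/(4a^2)$ choices of $s,t$. Hence
$uv\times I$ meets $\eta_2$ with conditional probability at least a constant
independent of $a$. We apply this to the edges of $Q$ in turn.
\end{proof}

\subsection{Comparison of boundary conditions}
The difference between plus and free correlations was bounded by a one-arm
probability in \cite{ADS,Bj}. In the ordered phase we need a bound by a
two-arm probability.

\begin{lemma}\label{twoarm}
For $x,y\in W$,
$$
\bigl(\el\s_x\s_y\er^+_\La-\el\s_x\s_y\er^\rf_\La\bigr)^4
\le8\,\Pm(x\lra\pd\La,\ y\lra\pd\La,\ x\nlra y).
$$
\end{lemma}

\begin{proof}
We regard the edges to $\G$ as a field $h\ge0$ supported on $\pd\La$. For
$U\subseteq W$, let $\el\cdot\er_{U,h}$ be the Ising model on the subgraph
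induced by $U$, with field $h$. For non-empty $C\subseteq W$, let
$$
I_C(F)=\sum_{\s\in\{-1,+1\}^C}F(\s)\sum_{\omega}\prod_{e\in\omega}
(e^{2J_e\s_e}-1),
$$
where $\omega$ ranges over connected graphs with vertex set $C$ contained in
$G$. With $H_C=\sum_{v\in C}h_v\s_v$, set
$$
z_C=I_C(1),\qquad w_C=I_C(e^{H_C}-1),\qquad u^x_C=I_C(\s_xe^{H_C}).
$$
These are non-negative, as is seen by expanding the exponentials. Moreover
$w_C=0$ unless $C$ meets $\pd\La$, and $I_C(\s_x)=0$.

Take two copies on $U$, and expand $\prod_e(1+\psi_e)$ as before. On each
cluster $C$, either $\s'=\s$ or $\s'=-\s$. We obtain a sum over partitions of
$U$ of a product of cluster weights. These weights are listed below for two
choices of the fields acting on $(\s,\s')$, together with the weight of the
cluster containing $x$ when a spin at $x$ is inserted.
$$
\begin{array}{c|c|c|c|c}
\text{fields}&\text{no insertion}&\s_x&\s'_x&\s_x\s'_x\\ \hline
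(h,0)&2z_C+2w_C&2u^x_C&0&0\\
(h/2,h/2)&2z_C+w_C&u^x_C&u^x_C&w_C
\end{array}
$$
Let $Y(U)$ and $\widetilde Y(U)$ be the partition functions of the first and
second rows. Let $P_U$ be the law of the random partition of $U$ with the
weights of the first row. By \eqref{psi}, $P_W$ is the law of the clusters
under $\Pm$.

Let $\Phi(K)$ be the sum of $\prod_Cw_C$ over all partitions of $K$, with
$\Phi(\varnothing)=1$. Then
$Y(U)=\sum_{K\subseteq U}\Phi(K)\widetilde Y(U\sm K)$, so that
$\mu(K)=\Phi(K)\widetilde Y(U\sm K)/Y(U)$ is a probability distribution. By
the table, for $x\in U$,
\begin{align*}
\el\s_x\er_{U,h}&=\sum_{C\ni x}2u^x_C\frac{Y(U\sm C)}{Y(U)}
=2\sum_{K\not\ni x}\mu(K)\el\s_x\er_{U\sm K,h/2},\\
\sum_{K\not\ni x}\mu(K)\el\s_x\er^2_{U\sm K,h/2}
&=\sum_{C\ni x}w_C\frac{Y(U\sm C)}{Y(U)}\le\tfrac12P_U(x\lra\pd\La).
\end{align*}
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{onearm}
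\el\s_x\er_{U,h}^2\le2P_U(x\lra\pd\La).
\end{equation}

Let $\Delta=\el\s_x\s_y\er^+_\La-\el\s_x\s_y\er^\rf_\La$, which is the mean
of $\s_x\s_y-\s'_x\s'_y$ under the fields $(h,0)$. Partitions in which $x$
and $y$ share a cluster contribute nothing. Therefore
$$
\Delta=\sum_{C'\ni y,\ C'\not\ni x}\nu(C')\el\s_x\er_{W\sm C',h},\qquad
\nu(C')=2u^y_{C'}\frac{Y(W\sm C')}{Y(W)}.
$$
The $\nu(C')$ sum to at most $\el\s_y\er_{W,h}\le1$. We apply
Cauchy--Schwarz and \eqref{onearm}, and then sum first over $C'$ with the
cluster $C_x$ of $x$ fixed:
$$
\Delta^2\le2\sum_{C'}\nu(C')P_{W\sm C'}(x\lra\pd\La)
=2\sum_{C}P_W(C_x=C)\el\s_y\er_{W\sm C,h}.
$$
The last sum is over sets $C$ that contain $x$, meet $\pd\La$, and do not
contain $y$. Given $C_x=C$, the remaining partition has law $P_{W\sm C}$. A
second application of Cauchy--Schwarz and \eqref{onearm} completes the proof.
\end{proof}

\section{The free and plus states}\label{sec-free}

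We prove Theorem \ref{uniq}(i). In view of Lemma \ref{twoarm}, what is needed
is a form of uniqueness of the infinite cluster that is uniform in the mesh.
We use a finite-volume version of the argument of Burton and Keane \cite{BK}.

Suppose that $\Delta:=\el\s_x\s_y\er^+-\el\s_x\s_y\er^\rf>0$ for some $x,y$,
and choose $r$ with $x,y\in B_r(0)$. Let $\La_n=B_n(0)$. By monotonicity in
the region, the corresponding difference in $\La_n$ is at least $\Delta$ for
every translate of $x,y$ lying in $\La_n$. Let $P_n$ be the measure $\Pm$ on
$\La_n$, with a mesh so small that the discretized differences are at least
$\Delta/2$ for the finitely many translates by $\ZZ^D$. By Lemma
\ref{twoarm}, whenever $B_r(z)\subseteq\La_n$,
\begin{equation}\label{lower}
P_n\bigl(\text{two distinct clusters each meet $B_r(z)$ and $\pd\La_n$}\bigr)
\ge b:=\Delta^4/128.
\end{equation}

For $\ell<s$, let $A_k(z;\ell,s)$ be the event that the restriction of
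$\omega$ to $B_s(z)$ has at least $k$ clusters that meet both $B_\ell(z)$
and $\pd B_s(z)$. This event decreases as $s$ increases. After passing to a
subsequence, we may assume that all the limits
$$
\pi_k(\ell,s)=\lim_{n\to\oo}\frac1{(2n+1)^D}
\sum_{z:\,B_s(z)\subseteq\La_n}P_n\bigl(A_k(z;\ell,s)\bigr)
$$
exist. They are unchanged if the sum is shifted by a fixed vector, or is
restricted to those $z$ beyond a fixed distance from the boundary.

We claim first that
\begin{equation}\label{three}
\pi_3(\ell,s)\to0\qquad\text{as }s\to\oo.
\end{equation}
Let $s$ be large and $B_{3s}(z)\subseteq\La_n$. Place disjoint boxes
$B_\ell(w)$ in $B_{s-1}(z)$, at least $c_\ell s^D$ in number and at fixed
positions relative to $z$. Call such a box a \emph{fork} if it is full and
if, in $B_s(z)\sm B_\ell(w)$, there are three clusters each of which meets
$\pd B_s(z)$ and is joined to $B_\ell(w)$ by an open edge. The second
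condition does not depend on $E(B_\ell(w))$, and it is implied by
$A_3(w;\ell,2s)$. By Lemma \ref{fill}, the box is a fork with probability at
least $p_\ell P_n(A_3(w;\ell,2s))$, where $p_\ell>0$.

In the open subgraph of $B_s(z)$, contract each fork to a vertex. Contract
also each maximal run of vertices of $\pd B_s(z)$ joined by open temporal
edges, and \emph{mark} the resulting vertices. Take a spanning forest, and
remove unmarked leaves repeatedly. Every fork survives with degree at least
three, and so there are no more forks than marked vertices. A temporal edge
is closed with probability at most $1-\theta_e^2\le4a$, whence the mean
number of marked vertices is at most $Cs^{D-1}$, uniformly in the mesh. On
averaging over $z$, we obtain $\pi_3(\ell,2s)\le C_\ell/s$. This proves
\eqref{three}.

Next, let $k=\lceil2/b\rceil$ and $s_0>r$. Choose $z_1,\dots,z_k\in\ZZ^D$ at
mutual distances greater than $2s_0$, and $\ell$ such that every
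$B_{s_0}(z_i)$ lies in $B_\ell(0)$. Let $s>\ell$ and
$B_{3s}(z)\subseteq\La_n$. Let $E_i$ be the event that two distinct clusters
of the restriction of $\omega$ to $B_s(z)$ each meet $B_r(z+z_i)$ and
$\pd B_s(z)$. Then
$$
A_2(z+z_i;r,2s)\subseteq E_i\subseteq A_2(z+z_i;r,s_0),
$$
and $P_n(E_i)\ge b$ by \eqref{lower}. Since
$\sum_{i<j}P_n(E_i\cap E_j)\ge kb-1\ge1$, there exist $i\ne j$ with
$P_n(E_i\cap E_j)\ge k^{-2}$.

Let $F$ be the event that $A_2(z+z_j;r,s_0)$ occurs, and that $E_j$ fails
once all edges of $E(B_r(z+z_i))$ are declared open. This event does not
depend on those edges. It contains $(E_i\cap E_j)\sm A_3(z;\ell,s)$, because
on the latter event exactly two clusters meet both $B_\ell(z)$ and
$\pd B_s(z)$, and each of them meets $B_r(z+z_i)$. If $F$ occurs and
$B_r(z+z_i)$ is full, then $E_j$ fails. By Lemma \ref{fill},
$$
\sum_{j=1}^kP_n\bigl(A_2(z+z_j;r,s_0)\sm A_2(z+z_j;r,2s)\bigr)
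\ge p_r\bigl[k^{-2}-P_n(A_3(z;\ell,s))\bigr].
$$
We average over $z$, let $n\to\oo$, and then let $s\to\oo$. By \eqref{three},
$$
\pi_2(r,s_0)-\lim_{s\to\oo}\pi_2(r,s)\ge p_rk^{-3}.
$$
The right side does not depend on $s_0$, and this is a contradiction for
large $s_0$. Hence the two-point functions of the two states are equal.

The extension to all even sets is as in \cite{Leb}. Let $A=A''\cup\{x,y\}$ be
a disjoint union, and suppose that $\el\s_{A''}\er^+=\el\s_{A''}\er^\rf$.
Lemma \ref{leb}, applied to the sets $A$ and $\{x,y\}$, gives in the
infinite-volume limit that
$$
0\ge\el\s_x\s_y\er^+\,\bigl|\el\s_A\er^+-\el\s_A\er^\rf\bigr|.
$$
Since $\el\s_x\s_y\er^+>0$, Theorem \ref{uniq}(i) follows by induction.
\qed

\section{Large deviations on thin sets}\label{sec-ld}

In this section we work in continuous time, with the plus boundary
condition.

\subsection{Thin sets}
By a cube of side $s$ we mean a translate of $\{1,\dots,s\}^D$. A finite set
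$S\subset\ZZ^D$ is \emph{thin} if
$$
|S\cap Q|\le6s\qquad\text{for every $s\ge1$ and every cube $Q$ of side $s$}.
$$
Subsets and translates of thin sets are thin.

Let $R\ge1$ be an integer. We partition $\ZZ^d\times\Sb$ into
\emph{$R$-blocks} $(Rv+\{0,\dots,R-1\}^d)\times I$, where $v\in\ZZ^d$, and
$I=\Sb$ or $I=[j,j+1)$ according as $\beta<\oo$ or $\beta=\oo$. The blocks
are indexed by $\ZZ^D$, and each has volume $R^dT$. Let $N_R(S)$ be the union
of the blocks indexed by $S$.

\begin{lemma}\label{trace}
Let $S$ be thin, $t\in\Sb$, and $N_t=\{v:(v,t)\in N_R(S)\}$. If
$g:\ZZ^d\to[0,\oo)$ has finite support, then
$$
\sum_{v\in N_t}g(v)\le18R^{d-1}\sum_{uv}|g(u)-g(v)|.
$$
\end{lemma}

\begin{proof}
On decomposing $g$ into level sets, and these into components, we may assume
that $g$ is the indicator function of a finite connected set $A$. Let $s$ be
the greatest number of values taken by a single coordinate on $A$. Since
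$d\ge2$, each of the corresponding $s$ hyperplanes contains an edge leaving
$A$. The sum on the right is therefore at least $s$. If $s<R$, then
$|A|\le s^d\le R^{d-1}s$. If $s\ge R$, the indices of the blocks meeting
$A\times\{t\}$ lie in a cube of side at most $3s/R$, whence
$|A\cap N_t|\le18(s/R)R^d$.
\end{proof}

\subsection{Two bounds for the Laplace transform}
The first bound is the main estimate of the paper. A weak negative field on
a thin set is unable to reverse the phase, because the interface that it
would have to create costs more than the field can gain.

\begin{lemma}\label{ratio}
Let $\rc<\rho'<\rho$, $m'=M(\rho')$ and $\kappa=(\rho-\rho')m'/36$. Let $S$
be thin, and let $\g$ be a step function supported on
$N_R(S)\subseteq\La$ with $0\le\g\le\kappa R^{1-d}$. Then
$$
\el e^{-\s(\g)}\er^+_{\La,\rho}\le
\exp\Bigl\{-2m'\int\g\Bigr\}\,\el e^{\s(\g)}\er^+_{\La,\rho}.
$$
\end{lemma}

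\begin{proof}
Let $\La=V\times I$. For $s\in[0,1]$, let $\el\cdot\er$ and $\el\cdot\er'$
be the plus measures on $\La$ with coupling $\rho'+s(\rho-\rho')$, and with
respective fields $s\g$ and $-s\g$. Let $Z_s$ and $Z_s'$ be their partition
functions, and $F(s)=\log(Z_s/Z'_s)$. We have that $F(0)=0$, and must show
that $F(1)\ge2m'\int\g$. Now,
\begin{align*}
\frac{dF}{ds}=\frac{\rho-\rho'}2\sum_{uv}\int_I
\bigl(\el\s_{(u,t)}\s_{(v,t)}\er&-\el\s_{(u,t)}\s_{(v,t)}\er'\bigr)\,dt\\
&+\int_\La\g(x)\bigl(\el\s_x\er+\el\s_x\er'\bigr)\,dx.
\end{align*}
By {\sc gks}, $\el\s_x\er\ge m'$ for all $x$. Let
$g(x)=1-\el\s_x\er'/\el\s_x\er$, and note that $g=0$ off $\La$. By Lemma
\ref{leb}, $0\le g\le2$ and
$$
\el\s_x\s_y\er-\el\s_x\s_y\er'\ge\el\s_x\er\el\s_y\er\,|g(x)-g(y)|
\ge m'^2|g(x)-g(y)|.
$$
Also, $\el\s_x\er+\el\s_x\er'=\el\s_x\er(2-g(x))\ge m'(2-g(x))$. Therefore
$$
\frac{dF}{ds}\ge2m'\int\g+m'\Bigl[18\kappa\int_I\sum_{uv}|g(u,t)-g(v,t)|\,dt
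-\int\g g\Bigr].
$$
The term in square brackets is non-negative, by Lemma \ref{trace}.
\end{proof}

\begin{lemma}\label{upper}
For $\rho,\eps>0$, there exist $h_0>0$ and $r_0$ such that the following
holds. If $0\le\g\le h_0$, and $\La$ contains all points within distance
$r_0$ of the support of $\g$, then
$$
\el e^{\s(\g)}\er^+_{\La,r}\le\exp\Bigl\{(M(\rho)+\eps)\int\g\Bigr\},
\qquad r\le\rho.
$$
\end{lemma}

\begin{proof}
Choose a box $\La_0$ about the origin, and then a constant $h_0>0$, such that
$\el\s_0\er^+_{\La_0,\rho,h_0}\le M(\rho)+\eps$. Let $r_0$ be the diameter of
$\La_0$. By {\sc gks} and translation invariance, for $s\in[0,1]$,
\[
\frac d{ds}\log\el e^{s\s(\g)}\er^+_{\La,r}
=\int\g(x)\el\s_x\er^+_{\La,r,s\g}\,dx\le(M(\rho)+\eps)\int\g.\qedhere
\]
\end{proof}

\subsection{Continuity of the magnetization}
The two bounds match only if $M(\rho')$ is close to $M(\rho)$. We show next
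that this can be arranged.

\begin{proof}[Proof of Theorem \ref{uniq}(ii)]
The function $M$ is right-continuous, being a decreasing limit of continuous
non-decreasing functions. For left-continuity, fix
$\rc<\rho_0<\rho_1<\rho$, and let $m=M(\rho)$, $m_0=M(\rho_0)$ and
$0<\eps<\frac12m_0$. Let $X$ be the average of $\s$ over a single $R$-block,
and let $K=(\rho_1-\rho_0)m_0RT/36$. By Lemmas \ref{ratio} and \ref{upper},
if $R$ and then $\La$ are large enough,
$$
\el e^{KX}\er^+_{\La,r}\le e^{K(m+\eps)},\qquad
\el e^{-KX}\er^+_{\La,r}\le e^{K(m+\eps-2m_0)},
\qquad r\in[\rho_1,\rho].
$$
By Markov's inequality, $m_0-m\le X\le m+2\eps$ except on an event of
probability at most $2e^{-K\eps}$. The product $(X+m-m_0)(m+2\eps-X)$ is
non-negative off this event, and is always at least $-6$. On taking its mean
and letting $\La\uparrow\ZZ^d\times\Sb$, we find that
\begin{equation}\label{quad}
\el X^2\er^+_r\le(m_0+2\eps)M(r)+(m-m_0)(m+2\eps)+12e^{-K\eps}.
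\end{equation}
Free correlations are left-continuous in the coupling, being increasing
limits of continuous non-decreasing functions. By Theorem \ref{uniq}(i),
$$
\liminf_{r\uparrow\rho}\el X^2\er^+_r\ge\el X^2\er^\rf_\rho
=\el X^2\er^+_\rho\ge m^2.
$$
In \eqref{quad}, let $r\uparrow\rho$, $R\to\oo$ and $\eps\downarrow0$ in that
order. We obtain $m^2\le m_0M(\rho-)+(m-m_0)m$, which is to say that
$M(\rho-)\ge m$.
\end{proof}

\subsection{The estimate for two copies}

\begin{theorem}\label{ld}
Let $\rho>\rc$. There exist $c>0$ and $R_0$ such that, for each $R\ge R_0$,
there exists $h>0$ with the following property. For every thin set $S$, and
all sufficiently large $\La$, two independent samples from
$\el\cdot\er^+_\La$ satisfy
$$
\Bigl\el\exp\Bigl\{-h\int_{N_R(S)}\s_x\s'_x\,dx\Bigr\}\Bigr\er^+_\La
\le e^{-cR|S|}.
$$
\end{theorem}

\begin{proof}
Let $m=M(\rho)$. By Theorem \ref{uniq}(ii), we may choose
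$\rho'\in(\rc,\rho)$ and $\eps>0$ such that
$\zeta:=\eps+2(m-M(\rho'))\le\frac14m^2$. With $\kappa$ as in Lemma
\ref{ratio}, let $h=\frac12\kappa R^{1-d}$, and take $R$ so large that
$2h\le h_0$. Write $N=N_R(S)$ and $L(\g)=\log\el e^{\s(\g)}\er^+_\La$.

Let $\g=\g_+-\g_-$ be a step function supported on $N$ with $|\g|\le h$. By
the Cauchy--Schwarz inequality and Lemmas \ref{ratio} and \ref{upper},
\begin{equation}\label{signed}
L(\g)\le\tfrac12L(2\g_+)+\tfrac12L(-2\g_-)\le m\int\g+\zeta\int|\g|.
\end{equation}
We condition on $\s'$ and apply \eqref{signed} with $\g=-h\s'1_N$. We then
average over $\s'$, applying \eqref{signed} with $\g=-hm1_N$. The logarithm
of the required expectation is thus at most
$$
\zeta h|N|-m^2h|N|+\zeta mh|N|\le-\tfrac12m^2h|N|
=-\tfrac14\kappa m^2T\cdot R|S|.
$$
The claim holds with $c=\frac14\kappa m^2T$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

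Theorem \ref{ld} concerns thin sets, and a path need not be thin. We
therefore extract from each path a thin subset, whose size is proportional
to the diameter of the path and which has few possible values.

\subsection{Skeletons}
A \emph{walk} is a finite sequence in $\ZZ^D$ whose consecutive terms are at
distance at most $1$ in the supremum norm.

\begin{lemma}\label{skel}
There exists $C_1=C_1(D)$ such that, for each $n\ge1$, there is a family
$\cS_n$ of thin subsets of $[-n,n]^D$ with the following properties.

(a) $|\cS_n|\le C_1^n$.

(b) All members of $\cS_n$ have the same size $k_n$, and $n/C_1\le k_n\le n$.

(c) Every walk that starts at $0$ and has diameter at least $n$ visits all
the points of some member of $\cS_n$.
\end{lemma}

\begin{proof}
For $n<100$, let $\cS_n=\{\{0\}\}$. For $n\ge100$ we proceed recursively,
with
$$
m=\lfloor\sqrt n\rfloor,\qquad g=\lfloor\sqrt m\rfloor,\qquad
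b=\lfloor n/(m+g)\rfloor.
$$
Stop the walk when its diameter first equals $n$. It then lies in
$[-n,n]^D$, and some coordinate $x_i$ ranges over an interval $[c,c+n]$. For
$0\le j<b$, there is a sub-walk that lies in the slab
$$
c+j(m+g)\le x_i\le c+j(m+g)+m
$$
and joins its two faces. This sub-walk has diameter at least $m$, so it
contains the translate, by its starting point, of a member of $\cS_m$. Call
this translate a \emph{piece}, and let $S$ be the union of the $b$ pieces.
We define $\cS_n$ as the family of all sets $S$ that arise in this way, so
that (c) holds.

We have that $k_n=bk_m\le n$ and $|\cS_n|\le((2n+1)^D|\cS_m|)^b$. Hence
$$
\frac{k_n}n\ge\Bigl(1-\frac2{\sqrt m}\Bigr)\frac{k_m}m,\qquad
\frac{\log|\cS_n|}n\le\frac{D\log(2n+1)}m+\frac{\log|\cS_m|}m.
$$
The successive values of $m$ in the recursion are at least $10$, and each is
at most the square root of its predecessor. Since $n<(m+1)^2$, the sums of
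the error terms are bounded uniformly in $n$, and (a) and (b) follow.

Finally, let $Q$ be a cube of side $s$. If $s\ge m$, then $Q$ meets at most
$3s/m$ slabs, and each piece has at most $m$ points. Thus
\begin{equation}\label{big}
|S\cap Q|\le3s\qquad\text{if }s\ge\lfloor\sqrt n\rfloor,
\end{equation}
and this holds trivially for $n<100$ also. If $g\le s<m$, then $Q$ meets at
most two slabs, and \eqref{big} applied to their pieces gives
$|S\cap Q|\le6s$. If $s<g$, then $Q$ meets at most one slab, and
$|S\cap Q|\le6s$ by induction. Therefore $S$ is thin.
\end{proof}

\subsection{Exploring the cluster of the ghost-vertex}
The lower bound of Theorem \ref{main} is in \eqref{ghs}, and the case
$\rho<\rc$ is Theorem \ref{known}(a). Let $\rho>\rc$. With $c$ and $R_0$ as
in Theorem \ref{ld}, fix $R\ge R_0$ such that
\begin{equation}\label{R}
\frac{cR}{2C_1}\ge1+\log(2C_1).
\end{equation}
Let $h$ be given by Theorem \ref{ld}, and let $p\in(0,1)$ be the constant of
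Lemma \ref{fill} for an $R$-block.

Let $x,y\in\ZZ^d\times\Sb$. We may assume that the block containing $y$ has
index $0$, and that the index of the block containing $x$ has norm $n\ge1$.
Write $k=k_n$. Let $\cS'$ be the family of all sets of size at least $k/2$
that are contained in some member of $\cS_n$. These sets are thin, and
$|\cS'|\le(2C_1)^n$. Take a large box $\La$ with small mesh $a$, and
consider the measure $P^{xy}$.

If $y\nlra\G$, then $\eta_1$ contains a path from $y$ to $x$ that avoids
$\G$. Whenever $\eta_1$ contains such a path, we select one by a fixed rule.
The indices of the blocks that it visits form a walk, and we select
$S\in\cS_n$ as in Lemma \ref{skel}(c). Thus $S$ is a function of $\eta_1$,
and every block indexed by $S$ contains a vertex joined to $y$ in $\eta_1$.

Reveal $\eta_1$, and reveal $\eta_2$ and $\xi$ except on the edge-sets $E(B)$
of the $k$ blocks $B$ indexed by $S$. Then repeat the following step for as
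long as possible. Find an unexamined block $B$ of $S$ that contains a vertex
joined to $\G$ by edges already known to be open, taking the first in some
fixed order. \emph{Examine} it, by revealing $\eta_2$ and $\xi$ on $E(B)$.

If an examined block is full, then $y\lra\G$. By Lemma \ref{fill}, each
examined block is full with probability at least $p$, conditional on the
history of the exploration. The probability that $y\nlra\G$ and that at
least $k/2$ blocks are examined is therefore at most $(1-p)^{k/2}$.

If fewer than $k/2$ blocks are examined, the unexamined blocks are indexed
by some $S'\in\cS'$. In this case $N_R(S')\nlra\G$. Indeed, an open path from
$\G$, stopped at its first vertex in $N_R(S')$, would use revealed edges
only, and the exploration would have continued. We conclude that
$$
P^{xy}(y\nlra\G)\le(1-p)^{k/2}
+\sum_{S'\in\cS'}P^{xy}\bigl(N_R(S')\nlra\G\bigr).
$$

Multiply by $\el\s_x\s_y\er$, apply \eqref{trunc} and \eqref{disc}, and let
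$a\to0$. Since $p$ does not depend on $a$,
$$
\el\s_x;\s_y\er^+_\La\le(1-p)^{k/2}+\sum_{S'\in\cS'}
\Bigl\el\exp\Bigl\{-h\int_{N_R(S')}\s_w\s'_w\,dw\Bigr\}\Bigr\er^+_\La.
$$
For large $\La$, Theorem \ref{ld} bounds each summand by
$\exp\{-cRn/(2C_1)\}$. We let $\La\uparrow\ZZ^d\times\Sb$ and use \eqref{R}
to obtain
$$
\el\s_x;\s_y\er^+\le(1-p)^{n/(2C_1)}+e^{-n}.
$$
Since $\|x-y\|\le R(n+1)+T$, the theorem is proved. \qed

\section{Consequences of exponential decay}\label{sec-cons}

\subsection{Correlation functions}
We recall a standard use of the {\sc fkg} inequality. Let $F$ and $F'$ be
functions of the spins in finite sets $A$ and $A'$, each of which changes by
at most $2K$ when one spin is reversed. The functions
$K\sum_{x\in A}\s_x\pm F$ and $K\sum_{y\in A'}\s_y\pm F'$ are increasing, and
therefore
\begin{equation}\label{fkg}
|\el F;F'\er|\le K^2\sum_{x\in A}\sum_{y\in A'}\el\s_x;\s_y\er.
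\end{equation}

\begin{theorem}\label{cor}
Let $d\ge2$, $\beta\in(0,\oo]$ and $\rho\ne\rc$, and let $C$, $\alpha$ be as
in Theorem \ref{main}.

(a) For finite sets $A$, $A'$ at distance $r$ from one another,
$$
0\le\el\s_A;\s_{A'}\er^+\le C|A||A'|e^{-\alpha r}.
$$

(b) The susceptibility $\int\el\s_0;\s_x\er^+\,dx$ is finite.

(c) With free, periodic or plus boundary conditions, the expectation of
$\s^{(3)}_u\s^{(3)}_v$ in the quantum model has the same infinite-volume
limit $\tau^\beta(u,v)$, and
$$
0\le\tau^\beta(u,v)-M(\rho)^2\le Ce^{-\alpha\|u-v\|}.
$$
\end{theorem}

\begin{proof}
Parts (a) and (b) follow from Theorem \ref{main}, {\sc gks} and \eqref{fkg}.
In (c), the quantum expectation is a space--time correlation at equal times.
By {\sc gks}, it lies between the free and plus correlations of any smaller
box. These have the same limit by Theorem \ref{uniq}(i), and Theorem
\ref{main} applies.
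\end{proof}

\subsection{The spectral gap}
Let $\beta=\oo$, and write $H=H_V^+$. By the Perron--Frobenius theorem, the
lowest eigenvalue $E_0$ of $H$ is simple, and its unit eigenvector $\Omega$
may be taken strictly positive in the basis of spin configurations. As
$I\uparrow\RR$, the plus measure on $V\times I$ converges to a stationary
measure $\el\cdot\er_V$ on $V\times\RR$. For a real function $F$ on
$\{-1,+1\}^V$, let $F_t$ be its value at time $t$. By the Feynman--Kac
formula,
\begin{equation}\label{fk}
\el F_0F_t\er_V=\bigl(F\Omega,\,e^{-|t|(H-E_0)}F\Omega\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{gapthm}]
Let $\rho\ne\rc$. Let $\Omega_1$ be a real unit eigenvector for the second
eigenvalue of $H$, and put $F=\Omega_1/\Omega$, so that $\el F_0\er_V=0$. By
\eqref{fk}, \eqref{fkg}, \eqref{ghs} and Theorem \ref{main}, there exists
$K=K(V)$ such that
$$
e^{-t\gap(H)}=\el F_0;F_t\er_V\le K^2|V|^2Ce^{-\alpha t},\qquad t>0.
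$$
On letting $t\to\oo$, we obtain $\gap(H)\ge\alpha$, whatever the set $V$.

Now let $\rho=\rc$, and suppose that $\gap(H_V^+)\ge g>0$ for all $V$. We use
the standard double-commutator sum rule. Let $X=\sum_{v\in V}\s^{(3)}_v$, and
let $\mu$ be the spectral measure of $H-E_0$ in the vector
$X\Omega-(\Omega,X\Omega)\Omega$. It is supported on $[g,\oo)$, and
$$
\int E\,d\mu(E)=\tfrac12\bigl(\Omega,[X,[H,X]]\Omega\bigr)
=2\sum_{v\in V}(\Omega,\s^{(1)}_v\Omega)\le2|V|.
$$
By \eqref{fk},
$$
\frac1{|V|}\sum_{u,v\in V}\int_\RR\el\s_{(u,0)};\s_{(v,t)}\er_V\,dt
=\frac1{|V|}\int\frac2E\,d\mu(E)\le\frac4{g^2}.
$$
Let $V$ increase through cubes. The integrands are non-negative. By
monotonicity in the region, for fixed $v-u$ and $t$ they approach their
infinite-volume values as the distance from $u$ to the boundary grows. By
Fatou's lemma, $\int\el\s_0;\s_x\er^+\,dx\le4/g^2$. On the other hand,
$M(\rc)=0$ by Theorem \ref{known}(b), so that
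$\el\s_0;\s_x\er^+\ge\el\s_0\s_x\er^\rf$. This contradicts Theorem
\ref{known}(a).
\end{proof}

\begin{remark}
The gap passes to infinite volume. If $\rho\ne\rc^\oo$, and $\varphi$ is any
limit of the ground states of $H_V^+$ as $V\uparrow\ZZ^d$, then every local
observable $O$ satisfies
$$
\varphi(O^*[H,O])\ge\alpha\bigl(\varphi(O^*O)-|\varphi(O)|^2\bigr),
$$
since this holds in each sufficiently large finite volume.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius,
\emph{Random currents and continuity of Ising model's spontaneous
magnetization}, Comm. Math. Phys. \textbf{334} (2015), 719--742.

\bibitem{AHL} T. Alcalde L\'opez, L. Heeney and M. Lis, \emph{The Ising
magnetisation field and the Gaussian free field}, arXiv:2602.05886.

\bibitem{BjT} J. E. Bj\"ornberg, \emph{Graphical representations of Ising and
Potts models}, PhD thesis, 2009.

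\bibitem{Bj} J. E. Bj\"ornberg, \emph{Vanishing critical magnetization in the
quantum Ising model}, Comm. Math. Phys. \textbf{337} (2015), 879--907;
arXiv:1405.6946.

\bibitem{BG} J. E. Bj\"ornberg and G. R. Grimmett, \emph{The phase transition
of the quantum Ising model is sharp}, J. Stat. Phys. \textbf{136} (2009),
231--273; arXiv:0901.0328.

\bibitem{Bod1} T. Bodineau, \emph{Slab percolation for the Ising model},
Probab. Theory Related Fields \textbf{132} (2005), 83--118.

\bibitem{Bod2} T. Bodineau, \emph{Translation invariant Gibbs states for the
Ising model}, Probab. Theory Related Fields \textbf{135} (2006), 153--168.

\bibitem{BKU} C. Borgs, R. Koteck\'y and D. Ueltschi, \emph{Low temperature
phase diagrams for quantum perturbations of classical spin systems}, Comm.
Math. Phys. \textbf{181} (1996), 409--446.

\bibitem{BK} R. M. Burton and M. Keane, \emph{Density and uniqueness in
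percolation}, Comm. Math. Phys. \textbf{121} (1989), 501--505.

\bibitem{CI} N. Crawford and D. Ioffe, \emph{Random current representation
for transverse field Ising model}, Comm. Math. Phys. \textbf{296} (2010),
447--474.

\bibitem{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi, \emph{Exponential
decay of truncated correlations for the Ising model in any dimension for all
but the critical temperature}, Comm. Math. Phys. \textbf{374} (2020),
891--921.

\bibitem{GLMX} H. Ge, X. Li, W. Mei and A. Xia, \emph{The semi-infinite Ising
model revisited: sharpness of the surface phase transition and exponential
decay of truncated correlations off criticality}, arXiv:2612.03704.

\bibitem{GPPS} T. S. Gunaratnam, C. Panagiotis, R. Panis and F. Severo,
\emph{Supercritical sharpness for Ising double random currents},
arXiv:2610.20583.

\bibitem{Io} D. Ioffe, \emph{Stochastic geometry of classical and quantum
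Ising models}, Methods of Contemporary Mathematical Statistical Physics,
Lecture Notes in Math., vol. 1970, Springer, 2009, pp. 87--127.

\bibitem{Leb} J. L. Lebowitz, \emph{Coexistence of phases in Ising
ferromagnets}, J. Stat. Phys. \textbf{16} (1977), 463--476.

\bibitem{LP} J. L. Lebowitz and C.-E. Pfister, \emph{Surface tension and
phase coexistence}, Phys. Rev. Lett. \textbf{46} (1981), 1031--1033.

\bibitem{Pf} P. Pfeuty, \emph{The one-dimensional Ising model with a
transverse field}, Ann. Physics \textbf{57} (1970), 79--90.

\bibitem{Ra} A. Raoufi, \emph{Translation-invariant Gibbs states of the Ising
model: general setting}, Ann. Probab. \textbf{48} (2020), 760--777.

\bibitem{Rath} B. R\'ath, \emph{A short proof of the phase transition for the
vacant set of random interlacements}, Electron. Commun. Probab. \textbf{20}
(2015).

\bibitem{Sev} F. Severo, \emph{Slab percolation for the Ising model
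revisited}, Electron. Commun. Probab. \textbf{29} (2024).

\end{thebibliography}
\end{document}
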